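# Cops and Robber on surfaces: a polynomial improvement of the linear genus bound

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

In Mohar's game [M] on a compact geodesic space $X$, the robber chooses the initial positions and a sequence of step lengths with infinite sum. In each step he moves and the cops respond. The cops win if the infimum of the distances between the robber and the cops is $0$. The least number of cops that can win is $c(X)$.

**Previous results.** Mohar proved $c(X)\le 2g+1$ for compact geodesic surfaces of genus $g\ge1$. He gave examples with $c(X)\ge g^{1/2-o(1)}$ and conjectured $c(X)=O(\sqrt g)$. Two cops suffice on hyperbolic surfaces [IMW], but the best general bound has remained linear.

The same is true for graphs of orientable genus $g$. Quilliot's bound $2g+3$ was improved to $\lfloor 3g/2\rfloor+3$ by Schröder [S], who conjectured $g+3$, and to $(4g+10)/3$ by Bowler, Erde, Lehner and Pitz [BELP]. Erde and Lehner [EL] announced a smaller linear coefficient. The existence of a sublinear bound is recorded as open in [B+].

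**Theorem 1.** *There is an absolute constant $\delta_0>0$ such that every compact geodesic space $X$ homeomorphic to a subset of a closed surface of Euler genus at most $g$, where $g\ge1$, satisfies*
$$c(X)=O(g^{1-\delta_0}).$$

This covers all compact geodesic surfaces, orientable or not, with any number of boundary components. It also covers metric graphs with arbitrary edge lengths.

Mohar [M] proved $c(H)\le c(X(H))\le c(H)+1$, where $X(H)$ is the connected graph $H$ with unit edge lengths. Hence **connected graphs of genus $g$ have cop number $O(g^{1-\delta_0})$, and Schröder's conjecture holds for all sufficiently large $g$.** Our $\delta_0$ is very small, and Mohar's conjecture remains open.

In terms of the number $n$ of vertices, the best known bound is $O(n^{3/4}\log n)$, due to Erde [E]. As reported there, Geneson independently obtained essentially the same bound. Section 9, which is independent of the rest of the paper, reaches the optimal exponent.

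**Theorem 2.** *Every connected graph $H$ on $n\ge2$ vertices has $c(H)=O(\sqrt n\log^2n)$. The same bound holds for $X(H)$.*

**Method.** We use a variant of Erde's entropy argument, in which a cop walks backwards along a predicted route of the robber. On a surface, neither the number of positions nor the number of scales is bounded in terms of $g$. We therefore spread a measure of mass $O(g)$ over the space and argue by induction on scale. If the robber passes through places of unusually small mass, the entropy argument concentrates cops ahead of him. Otherwise it is enough to defend a thin annulus.

Logarithms are natural and balls are closed. We assume throughout that $g$ is sufficiently large. The letter $C$ denotes absolute constants.

## 2. Preliminaries

### 2.1 Passing to a graph

Fix $\varepsilon>0$, and say that the robber is *caught* when a cop is within $2\varepsilon$ of him. It suffices to catch him from any position with a number of cops independent of $\varepsilon$, since we can then repeat with $\varepsilon\to0$. Strategies may use the history of play.

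Let the robber traverse each step along a geodesic in continuous time. The cops learn his destination before moving, so they can carry out any continuous-time response. A cop who catches him can follow him to the end of the step. Here and below, a geodesic is a shortest path.

Take a finite $\zeta$-net of $X$, and join net points at distance at most $\zeta'$ by geodesics, where $\zeta\ll\zeta'^2/\operatorname{diam}X$. The union can be made a finite graph. To do so, reroute each new geodesic along the first old one between their first and last common points. Then treat the two remaining pieces in the same way with the next old geodesic, and so on.

Call the resulting metric graph $G$ and its intrinsic metric $d$. It has Euler genus at most $g$. Cutting geodesics of $X$ into pieces of length $\zeta'/2$ shows that $d_X\le d\le d_X+O(\zeta')$ on $G$. Every $\zeta'$ time units, record a net point nearest to the robber. Join consecutive recorded points by geodesics of $G$, with a delay of one time step. This gives a continuous curve $v(t)$ in $G$ that stays within $O(\zeta')$ of the robber.

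Fix $\xi>0$, very small in terms of $\varepsilon$ and $g$. Take $\zeta'\ll\xi$, and subdivide $G$ so that it is simple with edges of length at most $\xi$. We identify the robber with $v$. Then:

* $d(v(t),v(t'))\le|t-t'|+\xi$.
* A cop at an end $a$ of a geodesic of $G$ of length $l$ can *guard* it after time $l$, meaning that the robber is caught if he comes within $\xi$ of it. As in [AF], the cop reaches and then tracks the point with parameter $\min(l,d_X(a,\text{true robber}))$.
* One extra cop, who always walks towards the robber, catches him if $v$ eventually stays in a set of diameter at most $\varepsilon$.

### 2.2 Gates

The next lemma is a form of the standard tree–cotree decomposition. A *root path* of a rooted forest joins a vertex to its root.

**Lemma 3.** *Let $H$ be a connected subgraph of $G$ of Euler genus $h$. Let $F$ be a spanning forest of $H$ with $q$ rooted trees, whose root paths are geodesics of $G$. There are $O(h+q)$ families ("frames"), each of at most six root paths ("gates"), whose union $\Gamma$ has the following properties.*

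*(a) Each component of $H\setminus\Gamma$ (a "cell") has a frame that contains its boundary and the roots of all its vertices.*

*(b) $O(1)$ cops catch a robber who eventually stays in $H\setminus\Gamma$.*

*Proof.* We may assume $H$ has an edge. Embed $H$ cellularly with Euler genus $h$. Triangulate by adding a vertex in each face, and attach these vertices to $F$ as leaves. The dual graph $T$ of the non-forest edges is connected and subcubic. By Euler's formula it has cycle rank $h+q-1$.

The *bag* of a triangle consists of the root paths of its corners, restricted to $H$. For a vertex $u$ of $H$, let $T_u$ be the set of triangles whose bags contain $u$. Walking around the subtree below $u$ shows that $T_u$ is connected in $T$. If $u$ and $u'$ are adjacent, then $T_u\cap T_{u'}\ne\emptyset$.

Fix a spanning tree of $T$. Mark the ends of the other edges of $T$, and one triangle at each root. Then mark the branch nodes of the smallest subtree containing the marked nodes. There are $O(h+q)$ marked nodes. Deleting them leaves $O(h+q)$ trees, each with at most two marked neighbours. Form one frame from each marked bag, and one from the neighbouring marked bags of each remaining tree.

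If a cell contains a vertex, the sets $T_u$ of all its vertices lie in one remaining tree $T'$. If $w$ is a boundary vertex of the cell, or the root of one of its vertices, then $T_w$ meets $T'$ and contains a marked node. It therefore contains a marked neighbour of $T'$. For a cell that is a single open edge, argue in the same way with a triangle containing that edge, using the triangle's own bag if it is marked. This proves (a).

For (b), restart whenever the robber changes cell. A robber who stays in one edge is caught, so we may track the last vertex $u$ he visited. Three cops guard a bag of $T'$. This confines $T_u$ to one branch of $T'$ at that node. Three more guard the adjacent bag in that branch, which frees the first three. The process terminates because $T'$ is finite. ∎

From now on, $\Gamma$ is the system obtained from $G$ and one shortest-path tree. It has $O(g)$ frames. A visit to $\Gamma$ is a *touch*. By (b), we may assume that touches occur at arbitrarily late times.

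## 3. Reduction to a local statement

**Proposition 4.** *There are absolute constants $C_1\ge1$ and $\delta_1>0$ with the following property. For every vertex $x$ and every $R\ge\varepsilon$, a team of at most $g^{1-\delta_1}$ cops can, after a finite set-up time, ensure the following unless the robber is caught.*

*(a) He never moves from outside $B(x,R)$ to $\Gamma\cap B(x,R/C_1)$.*

*(b) If he eventually stays in $B(x,R)$, then he eventually stays in a set of diameter at most $R/(100C_1)$.*

*Proof of Theorem 1 from Proposition 4.* Put $h=g^{1-\delta_1/2}$. Let $G[z,r]$ be the subgraph induced by the vertices of $B(z,r)$, and call it *heavy* if its Euler genus exceeds $h$. Greedily choose disjoint heavy subgraphs $G[x_i,r_i]$, smallest radius first. Euler genus is superadditive over disjoint subgraphs [MT], so there are at most $g/h$ of them. Every heavy $G[z,r]$ meets one with $r_i\le r$.

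For each $i$ we use two teams centred at $x_i$, and the radii $R_j=2^jC_1\max(r_i,\varepsilon)$ for $j\ge0$. In stage $j$, one team works with $R_j$ and, if $j\ge1$, the other works with $R_{j-1}$. If the robber is outside $B(x_i,R_j)$ after the first team is set up, we reassign the other team to $R_{j+1}$ and begin stage $j+1$.

Since $G$ is bounded, there is a last stage $j$. By (b), the robber eventually stays in a set of diameter at most $\rho_i=R_j/(100C_1)$. Moreover, one of the following holds:

* $j=0$, so $100\rho_i=\max(r_i,\varepsilon)$;
* $j\ge1$, so by (a) all late touches are more than $50\rho_i$ from $x_i$.

Let $\rho=\min_i\rho_i$. If $\rho\le\varepsilon$, he is caught. Otherwise he eventually stays in $G[z,2\rho]$, where $z$ is a vertex within $\xi$ of a late touch. If this subgraph were heavy, some $i$ would have $r_i\le2\rho$ and $d(z,x_i)\le4\rho$. This contradicts both alternatives. So he eventually stays in a non-heavy $G[z,r]$. The same is true if there are no heavy subgraphs at all.

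A final team of $O(h)$ cops cycles through the finitely many non-heavy subgraphs $G[z,r]$, moving on whenever the robber is outside the current one. In each, it applies Lemma 3 to a shortest-path tree from $z$, guards all the gates, and uses part (b). This team catches him. In total we have used $O(g^{1-\delta_1/2})$ cops. ∎

Sections 4–8 prove Proposition 4.

## 4. An interception lemma

This section adapts Erde's argument [E] to slow cops, partial observations and unequal team sizes. Fix
$$\lambda=1000,\qquad c=\frac1{\lambda+1},\qquad \Lambda=2^{17}.$$

Let $\Omega$ be a finite set of *scenarios*. Each consists of observations $O_1,\dots,O_m$ and labels $Y_1,\dots,Y_{2m}$.

A *plan* has a target $\tau\in\{1,\dots,m\}$, a shift $a\in\{0,\dots,\lambda\}$, and a price $k_\tau>0$. It chooses labels $Z_m,\dots,Z_0$ in this order, where $Z_j$ depends only on the observations up to index
$$t_j=\tau-a-(j+1)\lambda .$$
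Each pair $(Z_{j-1},Z_j)$ must equal $(Y_{\tau+j-1},Y_{\tau+j})$ in some scenario. A plan may also give up. It *succeeds* if $Z_0=Y_\tau$. We write $\mathrm H$ for Shannon entropy.

**Lemma 5.** *Suppose that every probability distribution on $\Omega$ satisfies*
$$\sum_{u\le m}\Big(\log k_u+(1-c)\mathrm H(Y_u)+c\,\mathrm H(Y_u\mid O_{\le u-2\lambda})\Big)+\sum_{u>m}\mathrm H(Y_u)\le mq .$$
*Then there are plans of total price at most $e^q(1+\log|\Omega|)$ such that in every scenario one of them succeeds.*

*Proof.* Fix a distribution, $\tau$ and $a$. Define a random plan as follows. Sample $Z_m$ from the law of $Y_{\tau+m}$. Then sample $Z_{j-1}$ from the law of $Y_{\tau+j-1}$ given $O_{\le t_{j-1}}$ and $Y_{\tau+j}=Z_j$, giving up if this is undefined. Let $p$ be the probability of success.

Compare this with a second experiment. There $Z_0=Y_\tau$, and $Z_j$ is sampled from the law of $Y_{\tau+j}$ given $O_{\le t_{j-1}}$ and $Y_{\tau+j-1}=Z_{j-1}$. By induction, $(O_{\le t_{j-1}},Z_{j-1},Z_j)$ has the law of $(O_{\le t_{j-1}},Y_{\tau+j-1},Y_{\tau+j})$ in this experiment. By Bayes' rule, the likelihood ratio of the first experiment to the second is
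$$\Pr(Y_{\tau+m}=Z_m)\prod_{j=1}^m\frac{\Pr(Y_{\tau+j-1}=Z_{j-1}\mid O_{\le t_{j-1}})}{\Pr(Y_{\tau+j}=Z_j\mid O_{\le t_{j-1}})}.$$
The second experiment always succeeds. Write $H_u(t)=\mathrm H(Y_u\mid O_{\le t})$ and note that $t_m\le0$. Jensen's inequality gives
$$\log\frac1p\le H_\tau(t_0)+\sum_{j=1}^m\big(H_{\tau+j}(t_j)-H_{\tau+j}(t_{j-1})\big).$$

Sum over $\tau$, and collect the terms involving a fixed $H_u$. The differences are drops of $H_u$ over disjoint intervals, all before $u-a-\lambda$. Together with the term $H_u(u-a-\lambda)$, which is present if $u\le m$, they total at most $\mathrm H(Y_u)$.

These terms omit the drop $H_u(t-1)-H_u(t)$ whenever $t\le u-a-\lambda$ and $t\equiv u-a-\lambda\pmod{\lambda+1}$. Each $t\le u-2\lambda$ is omitted for some $a$. Averaging over $a$ therefore saves at least $c(\mathrm H(Y_u)-H_u(u-2\lambda))$.

Thus some $\tau$ and $a$ give $k_\tau\le e^qp$. Fixing the random choices gives a deterministic plan with the same property. Apply this repeatedly to the uniform distribution on the scenarios not yet covered. The successive values of $p$ sum to at most $1+\log|\Omega|$. ∎

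## 5. The local setting

Fix $x$ and $R$. Let $W$ be a power of two with $g^\omega\le W<2g^\omega$, where the constant $\omega>0$ is chosen after all the other constants of Sections 5–7. Rescale distance and time so that $2R=W$. We may assume $\xi\le W^{-2}$ in these units.

We start a *session* whenever the robber is in $B(x,R)$ and no session is running. We end it when he reaches distance $W$ from $x$. Our cops will stay within $O(W)$ of $x$, so they can return to their starting positions in time $O(W)$. Sessions last at least $W/3$, so $O(1)$ teams can take turns. It therefore suffices to describe one session. All robber curves below lie in $B(x,W)$.

### 5.1 A measure

On each gate of each frame, choose $O(W)$ *portals* in $B(x,2W)$, so that every point of the gate in that ball is within distance $1$ of one of them. Portals are counted with multiplicity and are made vertices of $G$. To *guard a portal* is to guard the part of its gate within distance $1$ of it.

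Among the balls that are centred at portals and contain at least $W$ portals, greedily choose disjoint ones, smallest radius first. Let $Z$ consist of their centres and $x$. Then $|Z|=O(g)$.

Apply Lemma 3 to a forest of shortest paths to $Z$. This gives a second system $\Gamma'$ of $O(g)$ gates, which is used only in Lemma 8. Define a measure $\mu$ by placing

* mass $1/W$ at each portal,
* mass $1$ at the root of each gate of $\Gamma'$, and
* mass $g$ at $x$.

Its total mass $N_0$ satisfies $g\le N_0=O(g)$. A ball of mass at least $1$ contains a point of $Z$ or at least $W$ portals. The greedy choice therefore gives
$$\mu(B(w,\sigma))\ge1\ \Longrightarrow\ d(w,Z)\le5\sigma.\tag{1}$$

Put $\mu^*(w,\sigma)=\max(1,\mu(B(w,\sigma)))$. Given parameters $N$ and $r$, define the *sparsity*
$$\ell(w,\sigma)=\log\frac{N}{\mu^*(w,\min(\sigma,2r))}.$$
It is nonincreasing in $\sigma$. We write $\ell_0$ when $N=N_0$ and $r=W$.

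### 5.2 Windows

For each power of two $s\ge1$, run a clock that *ticks* whenever the robber first reaches distance $s$ from his position at the previous tick. Ticks are at least $s-\xi$ apart in time. All cops use the same clocks, and curves are always considered together with their ticks.

A *window* of scale $s\le r/\Lambda$ and length $m$ is a stretch of the curve that starts at an $s$-tick and contains exactly $m$ further $s$-ticks. Denote the tick positions by $y_0,\dots,y_m$ and the endpoint by $y_*$. The *gain* of the window is
$$\operatorname{gain}=\frac1m\Big(c\sum_{u=2\lambda+1}^m\ell(y_u,\Lambda s)-2\sum_{j=1}^m\ell(y_*,js)\Big).$$
We write $\operatorname{gain}_0$ for the gain computed with $\ell_0$. For $N\le N_0$ and $r\le W$,
$$\operatorname{gain}\le\operatorname{gain}_0+2\log(N_0/N).\tag{2}$$

We will apply Lemma 5 twice to families of windows with common $s$ and $m$. Each label will have a position in $G$, and $O_u$ will be known at tick $u$. We choose one representative window for each scenario.

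**Terminal labels.** Both applications use the same labels $Y_{m+1},\dots,Y_{2m}$. Put $\sigma_i=\min(2^{i+1}s,2r)$ for $i\ge0$. Among the possible endpoints with a given value $n=\lceil\ell(y_*,\sigma_i)\rceil$, fix a *$2\sigma_i$-net*. From now on this means a maximal set with pairwise distances greater than $2\sigma_i$. Let $z_i$ be a net point within $2\sigma_i$ of $y_*$.

For $2^i\le j<2^{i+1}$, let $Y_{m+j}$ be the point at fraction $(j-2^i)/2^i$ along a fixed geodesic from $z_i$ to $z_{i+1}$. Consecutive terminal labels are at most $12s$ apart.

The $\sigma_i$-balls around the net points are disjoint, and they will always lie in a set of mass $N$. So the net has at most $e^n$ points if these balls have mass at least $1$. It has at most $We^n$ points if the endpoints lie on $\Gamma$, since each ball then contains a portal.

**Executing plans.** Consecutive labels will have positions at most $100s$ apart. A plan is executed by $k_\tau$ cops, who walk to $Z_j$ as soon as it is chosen. They start at the last label chosen without observations. They reach $Z_0$ at least $800$ ticks before tick $\tau$. If $Z_0$ needs no observations, they start with all their preparations complete.

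Afterwards they retrace their steps, and they are ready again within $O(m)$ ticks. With $O(m)$ copies of each plan, we can therefore begin an attempt at every tick.

### 5.3 Tame curves

A curve is *tame* if it satisfies the following two conditions, where $C_2$ is a large absolute constant.

* **(T1)** Every window of length at most $W$ that ends on $\Gamma$ has $\operatorname{gain}_0\le C_2\log W$.
* **(T2)** If $\sigma\ge1$, $\mu(B(v(t),\sigma))\ge\sqrt g$, and the curve is defined on $[t-20\sigma,t]$, then this interval contains a touch.

Subcurves of tame curves are tame.

**Lemma 6.** *$O(g/W)$ cops can ensure that, whenever the robber touches $\Gamma$ uncaught, his curve in the current session is tame.*

*Proof. Condition (T2).* For each power of two $\sigma\in[1,W]$, take a $2\sigma$-net of the points $w\in B(x,W)$ with $\mu(B(w,\sigma))\ge\sqrt g$. The union $S$ of these nets has size $O(\sqrt g\log W)$.

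At each integer time at which the robber is in a cell, send one cop from each $z\in S$ to guard each portal of that cell's frame. Recall these cops at the next touch. A launch that is not recalled within time $10W$ guards all the portals of the frame, and then no further launches are needed. So $O(|S|W^2)$ cops suffice.

Suppose (T2) fails at time $t$. Some $z\in S$ is within $4\sigma$ of $v(t)$, and there was a launch in $[t-20\sigma,t-19\sigma]$. If the next touch is at $b$, it happens at least $d(z,b)+15\sigma-\xi$ after that launch. By then $b$ is guarded.

*Condition (T1).* Fix $s$ and $m$, and consider the windows that violate (T1). Let $f_u$ be the frame of the cell containing $y_u$, or a fixed frame through $y_u$ if $y_u\in\Gamma$.

Within the window, consider the last touch at or before tick $u$ and the first touch at or after it. Let $a_u$ and $b_u$ be portals of $f_u$ that cover these two touches. If there is no earlier touch, put $a_u=b_u$. Let $n_u$ be the number of ticks after tick $u$ up to the later touch. Set
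$$Y_u=(f_u,a_u,b_u,n_u).$$
Its position lies on a fixed geodesic from $b_u$ to $a_u$, at distance $\min(n_us,d(a_u,b_u))$ from $b_u$.

If there is no touch from tick $u$ to tick $u+1$, the two positions differ by at most $s$. Otherwise both are within $10s$ of $y_u$; for $Y_{u+1}$, this uses $d(a_{u+1},b_{u+1})\le(n_{u+1}+5)s$. The position of $Y_m$ is within $10s$ of $y_*$.

From tick $\tau$, the robber needs time at least $n_\tau s-1$ to make his next touch. So a cop executing a successful plan can guard $b_\tau$ in time. We take $k_\tau=1$.

Let $O_u$ consist of $f_u$ and a portal $p_u$ within $3\lambda s$ of $y_u$, if there is one. Each frame occurs in $O(W^3)$ labels, so
$$\mathrm H(Y_u)\le\log N_0+O(\log W).$$

For $u>2\lambda$, follow a geodesic from $y_u$ to $y_{u-2\lambda}$. If it avoids $\Gamma$, then $f_u=f_{u-2\lambda}$. Otherwise its first point on $\Gamma$ lies in $f_u$. Then $p_{u-2\lambda}$ exists, and $f_u$ has a portal within $6\lambda s$ of it. There are at most $W\mu^*(y_u,\Lambda s)$ such portals. Hence
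$$\mathrm H(Y_u\mid O_{\le u-2\lambda})\le\log N_0-\mathbb E\,\ell_0(y_u,\Lambda s)+O(\log W).$$

The rounded sparsities take $O(\log g)\le W$ values. The bound on the net sizes therefore gives
$$\mathrm H(Y_{m+j})\le2\,\mathbb E\,\ell_0(y_*,js)+O(\log W).$$

Finally, $\log|\Omega|=O(W\log g)$. By Lemma 5, at most $gW^{O(1)-C_2}$ cops handle all $s$ and $m$. Take $C_2$ large. ∎

## 6. The structure of an approach

An *$r$-approach to $y$* is a curve in $B(y,r)$ that starts at distance $r$ from $y$ and ends at $y$.

An *instance* is a triple $(U,r,D)$, where $U\subseteq G$ has mass $N=\mu(U)\ge g^{0.9}$, $r\in[\log g,W/4]$ is a power of two, and $D\ge1$. Sparsity is computed with this $N$ and $r$. Let $\mathcal F(U,r,D)$ be the family of tame $r$-approaches to points $y$ such that
$$B(y,20r)\subseteq U\qquad\text{and}\qquad \ell(y,\sigma)\le D(r/\sigma)^2\quad(0<\sigma\le r).$$

The *cost* of a subfamily is the least number of cops who can do the following. Starting from positions of their choice and never leaving $U$, they catch the robber by the time he has traversed a member of the subfamily. The traversal may begin at any time after they start. Cost is subadditive.

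The *roughness* $\Psi$ of a window of scale $s$ is the supremum of $(\sigma/s)^2\ell(w,\sigma)$ over its points $w$ and all $\sigma\le s$. In Sections 6 and 7 we consider windows with $r/\log g\le s\le r/\Lambda$, and the inequality
$$\operatorname{gain}\le6D+\eta\Psi+2\log(r/s).\tag{3}$$

For an approach $v$ to $y$, put $\rho(t)=\max_{t'\ge t}d(v(t'),y)$. This function is continuous and nonincreasing, and runs from $r$ to $0$. Its drop over a stretch of $v$ is at most the diameter of that stretch.

**Lemma 7.** *There are absolute constants $L,K\ge1$ with the following property. Suppose that $v\in\mathcal F(U,r,D)$, and that every window of $v$ of length at most $L$ ending on $\Gamma$ satisfies (3) with $\eta=L^{-3}$. Then*
$$\ell(v(t),\sigma)\le KD(r/\sigma)^{7/4}\qquad\text{whenever }\rho(t)\ge r/4\text{ and }0<\sigma\le r.\tag{4}$$

*Proof.* Choose $L$ large, and then $K$ much larger. In this proof $C$ is independent of both. It suffices to show that
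$$\Theta:=\sup_{t,\ \sigma\le r}\ \ell(v(t),\sigma)\,\sigma^{7/4}(\rho(t)+\sigma)^{1/4}r^{-2}\le KD/2 .$$
Suppose not. Choose $t$ and a power of two $\sigma$ at which the expression is at least $\Theta/8$. Put $h=\ell(v(t),\sigma)$. Then
$$\log N_0\ge h\ge\frac{KD\,r^2}{16\,\sigma^{7/4}(\rho(t)+\sigma)^{1/4}}\ge\frac{KD}{20}\Big(\frac r\sigma\Big)^{7/4}.\tag{5}$$

Put $s=\sigma/(2\Lambda)$ and $s'=s/(32\Lambda)$. By (5), $s'\ge r/\log g\ge1$. Let $J$ be the stretch from time $t$ to the $L$-th following $s$-tick, or to the end of $v$ if that comes first. Its diameter is at most $L\sigma$. By the choice of $(t,\sigma)$, every point $w$ of $J$ satisfies
$$\ell(w,z\sigma)\le CL^{1/4}(z^{-7/4}+z^{-2})h+D\qquad(z>0).\tag{6}$$
For $z\sigma\ge2r$ this uses $\ell(w,2r)\le\ell(y,r)\le D$.

By (3), (5) and (6), we have:

> (∗) Every window in $J$ of scale $s$ or $s'$ and length at most $L$ that ends on $\Gamma$ has gain at most $h/L^2$.

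We also use two simple facts. Every $w$ within $\Lambda s=\sigma/2$ of $v(t)$ has $\ell(w,\Lambda s)\ge h$. Every ball of sparsity at most $h/4$ has mass at least $NN_0^{-1/4}\ge\sqrt g$.

*Case 1: some touch $y_*$ in $J$ has $\ell(y_*,s)\le L^{-1/2}h$.*

Then $d(y_*,v(t))>\Lambda s$. So the window from the first $s$-tick of $J$ to $y_*$ has length $m>2\lambda$. Its tick $y_{2\lambda+1}$ is within $\Lambda s$ of $v(t)$, so $\ell(y_{2\lambda+1},\Lambda s)\ge h$. By (6),
$$m\cdot\operatorname{gain}\ge ch-2h\sum_{j\ge1}\min\big(L^{-1/2},CL^{1/4}j^{-7/4}\big)-2LD .$$
Splitting the sum at $j=L^{3/7}$ shows that it is $O(L^{-1/14})$. The gain is therefore at least $ch/(2L)$, contradicting (∗).

*Case 2: there is no such touch.*

We claim that every point $w$ of $J$ satisfies
$$\ell(w,s/32)>L^{-1/2}h.\tag{7}$$
Otherwise $d(w,v(t))>\Lambda s$, and (T2) gives a touch $y_*$ in $J$ at most $20s/32$ earlier. Then $B(w,s/32)\subseteq B(y_*,s)$, which puts us in Case 1.

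If $J$ reached the end of $v$, we would have $\rho(t)\le L\sigma$. Then (5) and (7) would contradict $\ell(y,s/32)\le CD(r/\sigma)^2$, since $K$ is large. So $J$ contains $L$ ticks of scale $s$, and hence more than $L$ ticks of scale $s'$. Number the first of the latter $0,\dots,L$.

By (6), the ball of radius $L^{1/4}\sigma$ at tick $L$ has sparsity at most $h/4$. Since $Ls'/4\ge20L^{1/4}\sigma$, condition (T2) gives a touch between ticks $\lceil L/2\rceil$ and $L$. By (6) and (7), the window from tick $0$ to this touch has gain at least
$$\tfrac c2L^{-1/2}h-CL^{-3/4}h-2D .$$
This again contradicts (∗). ∎

Put $\gamma=10^{-9}/K$. Call an instance *admissible* if $N\ge g^{1-\gamma}$ and $D\le\gamma\log g$.

**Lemma 8.** *For an admissible instance, $\mathcal F(U,r,D)$ has cost at most $N$.*

*Proof.* Each member $v$ also belongs to $\mathcal F(G,r,3\gamma\log g)$. For that instance, the hypothesis of Lemma 7 follows from (T1) and (2), because $C_2\log W\le\gamma\log g$.

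Consider the stretch of $v$ between its first visits to distances $r/2$ and $r/4$ from $y$. By (4), each of its points $w$ has $\ell_0(w,r/1000)<\log N_0$. By (1), $d(w,Z)\le r/200$.

The vertices of this stretch therefore have more than six different roots in $Z$. By Lemma 3(a), the stretch meets a gate of $\Gamma'$. It does so within $r/200$ of that gate's root, because the gate is a shortest path to $Z$.

For every gate of $\Gamma'$ whose root $z$ satisfies $B(z,r/200)\subseteq U$, guard the part within $r/200$ of $z$. This uses at most $\mu(U)$ cops, and they are ready before the stretch begins. ∎

Call $v\in\mathcal F(U,r,D)$ *quiet* if (3) holds for every window of length at most $m_1$ that either ends on $\Gamma$ or has $\Psi\le D/\eta$. The constants $m_1\ge L$ and $\eta\le L^{-3}$ are fixed in the next lemma. Quiet curves satisfy (4).

**Lemma 9.** *There are absolute constants $K_1,M,m_1,\eta$ with the following property. If $D\ge1/\eta$, every quiet $v\in\mathcal F(U,r,D)$ contains an $s$-approach to a point $w\in B(y,r/2)$, where $s\in[r/M,r/128]$ is a power of two, such that*
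$$\ell(w,s)\le K_1D,\qquad \ell(w,\sigma)-\ell(w,32s)\le\tfrac D2(s/\sigma)^2\quad(0<\sigma\le s).$$

*Proof.* Let $n$ be a large integer constant, with $m_1$ and $1/\eta$ large in terms of $n$. For $n\le k\le2n$, put
$$s_k=r\Lambda^{-k},\qquad I_k=\{t:\ r/4\le\rho(t)\le(1+2^{n-k})r/4\},\qquad a_k=\min_{t\in I_k}\ell(v(t),s_k).$$

For $k<2n$, choose a time in $I_{k+1}$ that attains $a_{k+1}$. The part of $I_k$ before this time traces a set of diameter at least $2^{n-k}r/8$. So $I_k$ contains a window of scale $s_{k+1}$ and length $m=2^{n-k}\Lambda^{k+1}/16$ that ends at this time.

By (4), its roughness is at most $KD\Lambda^{4n}\le D/\eta$. By (3), its gain is at most $8D$. Also by (4),
$$\sum_{j\le m}\ell(y_*,js_{k+1})\le\sum_{j\ge1}\min\big(a_{k+1},KD\Lambda^{2k+2}j^{-2}\big)\le2\Lambda^{k+1}\sqrt{KDa_{k+1}} .$$
It follows that
$$\tfrac c2a_k\le8D+C2^{k-n}\sqrt{Da_{k+1}}.$$
So $x_k=\max(1,a_k/D)$ satisfies $x_k\le C2^{k-n}\sqrt{x_{k+1}}$. Since $x_{2n}\le K\Lambda^{4n}$, iteration gives $x_n\le K_1$ for an integer $K_1$ *independent of $n$*.

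Let $w$ attain $a_n$, so that $\ell(w,s_n)\le K_1D$. For $i\ge0$ put
$$b_i=\ell(w,2^{-i-1}r)-\ell(w,2^{-i}r)$$
if $2^{-i}r>s_n$, and put $b_i=0$ otherwise. The numbers
$$E_j=\sum_{i\ge j-5}4^{-\max(i-j,0)}b_i\qquad(j\ge7)$$
sum to at most $7K_1D$. Hence $E_j\le D/2$ for some $j\le7+14K_1$. Put $s=2^{-j}r$ and $M=2^{7+14K_1}$.

For $s_n\le\sigma\le s$, we have $(\sigma/s)^2\big(\ell(w,\sigma)-\ell(w,32s)\big)\le E_j$. For $\sigma<s_n$, inequality (4) bounds the same quantity by $KDM^2\Lambda^{-n/4}$. This is at most $D/2$ for large $n$.

Finally, $v$ starts at distance at least $r/2$ from $w$, so it contains an $s$-approach to $w$. ∎

## 7. Induction on scale

Put $\delta=1/(20\log_2M)$. Choose the following constants in order, each sufficiently large or small in terms of the earlier ones:

1. a power of two $A\ge10/\eta$;
2. a large integer $D_0$;
3. a large power of two $Q$;
4. a small $\kappa>0$, and $\beta=\kappa^2$;
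5. a small $\omega>0$.

Define
$$f(N,r)=N\Big(\frac{N_0}N\Big)^{\beta}\Big(\frac{\sqrt W}r\Big)^{\delta},\qquad \Phi(D)=D^{1/10}e^{D_0+\kappa D}.$$

**Proposition 10.** *Let $(U,r,D)$ be admissible with $D\ge D_0$.*

*(I) If $D=D_0$, then $\mathcal F(U,r,D)$ has cost at most $f(N,r)$.*

*(II) In general, it has cost at most $\Phi(D)f(N,r)$.*

We prove both parts together by induction on $r$. Lemma 8 suffices if $r\le\sqrt W$, if $N\le N_0W^{-1/\beta}$, or, for (II), if $D\ge\kappa^{-1}\log W$. Assume that none of these holds.

Call an instance *central* if its parameters satisfy
$$r\ge W^{1/3},\qquad N\ge N_0W^{-2/\beta},\qquad D_0\le D\le\kappa^{-1}\log W .$$

### Step 1: curves that are not quiet

**Claim.** *For every central instance whose scale is at most the current one, the non-quiet curves have cost at most $e^{-3D}f(N,r)$.*

*Proof.* Consider a window witnessing that a curve is not quiet. Either $\Psi\le D/\eta$, or the window ends on $\Gamma$. In the second case, (T1) and (2) give
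$$\eta\Psi<\operatorname{gain}\le(C_2+4/\beta)\log W.$$
So $\psi:=\max(D_0,\lceil\Psi\rceil)$ is $O(\log W)$, with a constant independent of $\omega$. Put $r'=s/(64A)$ and $D'=(64A)^2\psi$. For small $\omega$,
$$r'\ge\log g,\qquad D'\le\gamma\log g,\qquad Ne^{-D'}\ge g^{1-\gamma}.\tag{8}$$

Fix $s$, $m$ and $\psi$. Classify the windows by the integers $\lceil\ell(y_u,s)\rceil$, $\lfloor\ell(y_u,\Lambda s)\rfloor$ and $\lceil\ell(y_*,\sigma_i)\rceil$. These lie in $[0,\psi]$, so there are $\psi^{O(1)}$ classes. Fix one class.

*Clusters.* We use ball carving, as in sparse covers [AP]. For a fixed $u$, take a $2s$-net $p_1,p_2,\dots$ of the possible points $y_u$. The balls $B(p_i,s)$ are disjoint, and each has mass at least $\nu=Ne^{-\psi}$.

Starting from $V_1=U$, define
$$V_i^-=V_i\cap B(p_i,\theta_i),\qquad U_i=V_i\cap B(p_i,\theta_i+s/A),\qquad V_{i+1}=V_i\setminus V_i^- .$$
Divide $[2s,3s]$ into $A$ equal intervals. By pigeonholing, we can choose $\theta_i\in[2s,3s-s/A]$ so that
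$$\mu(U_i)\le P\big(\mu(V_i^-)+\nu\big),\qquad\text{where }P=(2e^\psi)^{1/A}.$$
The sets $V_i^-$ are disjoint, and so are the balls $B(p_i,s)$. Hence for every $S\subseteq U$,
$$\sum_{i:\,B(p_i,3s)\subseteq S}\mu(U_i)\le2P\mu(S).\tag{9}$$

Let $i$ be the first index for which $V_i^-$ meets $B(y_u,20r')$. It exists because the $p_i$ form a net. Since $40r'\le s/A$, the cluster $U_i$ contains this ball. Set $O_u=Y_u=U_i$, with position $p_i$.

Refine the classes by also fixing $h_u=\lceil\log(N/\mu(Y_u))\rceil\le D'+1$. There are still $\psi^{O(1)}$ classes.

*Entropy.* By (9), $Y_u$ has at most $2Pe^{h_u}$ values. Now fix the value of $Y_{u-2\lambda}$, and take $y_u$ from any one window with that value. For every possible value $U_i$ of $Y_u$, the ball $B(p_i,3s)$ lies in $B(y_u,\Lambda s)$. By (9), $Y_u$ then has at most
$$2Pe^{h_u-\lfloor\ell(y_u,\Lambda s)\rfloor}$$
values. The terminal labels satisfy $\mathrm H(Y_{m+j})\le2\ell(y_*,js)+2$.

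*Prices.* Between ticks $u-1$ and $u$, the robber traverses a member of $\mathcal F(Y_u,r',D')$. This instance is admissible by (8). By induction, its cost is at most
$$k_u=\big\lfloor\Phi(D')f(Ne^{1-h_u},r')\big\rfloor .$$
The cops executing a plan take up the starting positions for the cluster $Z_0$, and they run its strategy from tick $\tau-1$ to tick $\tau$. If the plan succeeds, the robber is caught. Each move stays within $20r$ of the endpoint of some curve in $\mathcal F(U,r,D)$, and hence stays in $U$.

*Counting.* The terms $h_u$ from the entropies and from the prices cancel up to $\beta h_u$. So Lemma 5 applies with
$$q=\log f(N,r)-\min\operatorname{gain}+D_0+\log(r/s)+\psi/A+(\beta+\kappa)D'+O(\log\psi).$$
Here $\psi/A+(\beta+\kappa)D'\le\eta\psi/4$. Every gain exceeds $6D+\eta(\psi-D_0)+2\log(r/s)$.

The classes, the copies of the plans, and the factor $1+\log|\Omega|$ contribute a further factor $\psi^{O(1)}$. These implied constants depend only on $A$ and $m_1$. For large $D_0$, the number of cops needed for the given $s,m,\psi$ is therefore at most
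$$f(N,r)\,e^{-4D}\,(s/r)\,e^{-\eta\psi/2}.$$
Summing over $s$, over $m\le m_1$ and over $\psi\ge D_0$ proves the Claim. ∎

### Step 2: proof of (II)

Put $\Delta_i=\max(D_0,2^{-i}D)$, and let $n\ge1$ be least with $\Delta_n=D_0$. Then $n\le\log_2D$.

For $1\le i\le n$ and each power of two $s\in[r/M^i,r/2]$, let $S(i,s)$ be the set of points $w$ such that $B(w,32s)\subseteq U$ and
$$\mu(B(w,s))\ge Ne^{-2K_1D},\qquad \log\frac{\mu^*(w,32s)}{\mu^*(w,\sigma)}\le\Delta_i(s/\sigma)^2\quad(0<\sigma\le s).$$
For each $z$ in a $2s$-net of $S(i,s)$, put $U_z=B(z,22s)$. The instances $(U_z,s,\Delta_i)$ are central, because $2K_1\kappa\le1$ and $M^n=(\log W)^{O(1)}$.

If $w\in S(i,s)$ is within $2s$ of $z$, then $B(w,20s)\subseteq U_z\subseteq B(w,32s)$. So every tame $s$-approach to $w$ belongs to $\mathcal F(U_z,s,\Delta_i)$.

The balls $B(z,s)$ are disjoint, so $\sum_z\mu(U_z)\le e^{\Delta_i}N$. Since each $\mu(U_z)\ge Ne^{-2K_1D}$,
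$$\sum_zf(\mu(U_z),s)\le e^{\Delta_i+2\beta K_1D}M^{\delta n}f(N,r)\le e^{\Delta_i+\kappa D}D^{1/20}f(N,r).\tag{10}$$

Deploy the cops of the Claim for $(U,r,D)$, and for all these instances with $i<n$. For the instances with $i=n$, deploy the cops given by (I) at the smaller scale.

Let $v\in\mathcal F(U,r,D)$. If $v$ is not quiet, the robber is caught. Otherwise Lemma 9 gives a subcurve belonging to an instance with $i=1$, and we repeat the argument with that subcurve. The lower bound on mass in the definition of $S(i,s)$ persists, because $\sum_{i<n}K_1\Delta_i\le2K_1D$. He is caught at level $n$ at the latest.

There are $O(\log^2D)$ pairs $(i,s)$. For $i<n$, the factor $e^{-3\Delta_i}$ in the Claim absorbs the factor $e^{\Delta_i}$ in (10). So the total cost is at most
$$C(\log D)^2D^{1/20}e^{D_0+\kappa D}f(N,r)\le\Phi(D)f(N,r).$$

### Step 3: proof of (I)

By the Claim, the non-quiet curves cost at most $f(N,r)/2$.

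Take an $(r/8)$-net of the endpoints of the quiet curves. The balls of radius $r/16$ around its points are disjoint, and each has mass at least $Ne^{-256D_0}$. So the net has at most $e^{256D_0}$ points.

For each net point $z$, split $\{w:\ r/2\le d(z,w)<3r/4\}$ into $Q$ annuli of equal width. Let $U_z$ be one of mass at most $N/Q$. Put $s=r/(256Q)$ and $D'=KD_0(256Q)^2$.

A quiet curve that ends within $r/8$ of $z$ contains an $s$-approach to a point $w$ on the middle level of $U_z$. We have $B(w,20s)\subseteq U_z$ and $d(w,y)\ge3r/8$. By (4), this approach belongs to $\mathcal F(U_z,s,D')$. Also by (4), $\mu(U_z)\ge Ne^{-D'}$, so the instance is admissible.

By (II) at scale $s$, the quiet curves cost at most
$$e^{256D_0}\,Q^{\beta-1}(256Q)^\delta\,(D')^{1/10}e^{D_0+\kappa D'}f(N,r).$$
Apart from the factor $e^{\kappa D'}$, the total exponent of $Q$ is $\beta-1+\delta+1/5<-1/2$. Taking $Q$ large and then $\kappa\le1/D'$ makes this cost at most $f(N,r)/2$. This proves Proposition 10. ∎

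## 8. Proof of Proposition 4

Let $C_1$ be a power of two with $C_1^2\ge32/\omega$. Put $U=B(x,10W)$, so that $N=N_0$. Put $D=C_3\log W$, where $C_3=4C_2/c$. Let $r_a=W/4$, and let $r_b$ be the largest power of two that is at most $W/(1000C_1)$.

Deploy the cops of Lemma 6. Deploy also those of Proposition 10(II) for the admissible instances $(U,r_a,D)$ and $(U,r_b,D)$. We may assume $\kappa C_3\le\delta/10$. The number of cops is then $O(gW^{-\delta/3})$. Even allowing for the $O(1)$ teams that take turns, this is at most $g^{1-\delta_1}$ with $\delta_1=\omega\delta/4$.

**(a)** Suppose that the robber moves uncaught from outside $B(x,R)$ to a point $y\in\Gamma\cap B(x,R/C_1)$. His route ends with an $r_a$-approach inside one session, and this approach is tame by Lemma 6.

For $\sigma\ge W/C_1$, the ball $B(y,\sigma)$ contains $x$, so $\ell(y,\sigma)=O(1)$. For smaller $\sigma$,
$$\ell(y,\sigma)\le\log N_0\le(2/\omega)\log W\le D(r_a/\sigma)^2 .$$
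So the approach belongs to $\mathcal F(U,r_a,D)$, and he is caught.

**(b)** Suppose that he is never caught and eventually stays in $B(x,R)$, but that every tail of his curve has diameter greater than $R/(100C_1)\ge5r_b$. One session then lasts for ever. Its curve is tame, because touches occur at arbitrarily late times. Every sufficiently late point is the end of an $r_b$-approach.

Put $\sigma=r_b/C_1$. Suppose that $\ell_0(v(t),\sigma)\le D$ at some late time $t$. Then the approach ending there belongs to $\mathcal F(U,r_b,D)$, where radii below $\sigma$ are handled by $\log N_0\le C_1^2D$. So he would be caught.

Hence $\ell_0(v(t),\sigma)>D$ at all late times. Take a late window of scale $s=\sigma/\Lambda$ and length $W$ that ends on $\Gamma$. We have $\ell_0(y_*,js)=O(1)$ whenever $js\ge W$, and this excludes only a bounded number of indices $j$. Therefore
$$\operatorname{gain}_0\ge cD/2-O(1)>C_2\log W,$$
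contradicting (T1). This proves Proposition 4, and with it Theorem 1. ∎

## 9. Proof of Theorem 2

Erde's argument takes a union bound over all robber walks, which costs a factor of the diameter. We take a union bound only over $O(\log n)$ checkpoints and allow the robber to adapt between them.

Let $D$ be the diameter of the graph, and put $m=\lceil\log n\rceil$ and $T=mD$. Consider a game with one cop, who starts at a fixed vertex $y_0$. The robber walks $x_0,\dots,x_T$, and for $t\ge1$ the cop chooses $y_t$ after seeing $x_t$. The cop wins if $y_T=x_T$.

The robber's *skeleton* is $S=(x_0,x_D,\dots,x_{mD})$. A *committed* robber strategy secretly fixes $S$ in advance. It may otherwise react to the cop in any way that realises $S$.

**Lemma 11.** *Against any probability distribution on committed strategies, the cop can win with probability at least $p=e^{-1}n^{-1/2}$.*

*Proof.* Let $Z=x_T$, and write $\mathrm I$ for mutual information. By the chain rule, there is $j<m$ such that $S'=(x_0,x_D,\dots,x_{jD})$ and $a=(j+1)D$ satisfy
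$$\mathrm I(x_a;Z\mid S')\le(\log n)/m\le1 .$$
The cop waits until time $jD$. She then samples $y_a$ from the law of $x_a$ given $S'$, and goes there by a fixed walk of length $D$.

From now on, histories begin at time $a$. For $t>a$, let $\pi_t(\,\cdot\mid S',Z,x_{<t},y_{<t})$ be the conditional law of the robber's move when the cop plays the fixed sequence $y_{<t}$. The same kernel governs his moves against any cop who uses only $S'$, these histories and fresh randomness.

Define a symmetric law $J$ as follows.

1. Sample $(S',Z)$.
2. Sample $x_a$ and $y_a$ independently from the law of $x_a$ given $(S',Z)$.
3. For $t>a$, independently sample
$$x_t\sim\pi_t(\,\cdot\mid S',Z,x_{<t},y_{<t}),\qquad y_t\sim\pi_t(\,\cdot\mid S',Z,y_{<t},x_{<t}).$$

Under $J$, both walks end at $Z$.

Write $h_t=(S',x_{<t},y_{<t})$. The real cop samples $y_t$ from $J(\,\cdot\mid h_t,x_t)$, and moves arbitrarily if this is undefined. Let $P$ be the law of the resulting play. With mutual information computed under $J$,
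$$\mathrm{KL}(J\,\|\,P)=\mathrm I(y_a;Z\mid S')+\sum_{t>a}\mathrm I(y_t;Z\mid h_t,x_t).$$

Since $x_t$ and $y_t$ are independent given $(h_t,Z)$, and $J$ is symmetric,
$$\mathrm I(y_t;Z\mid h_t,x_t)\le\mathrm I(y_t;Z\mid h_t)=\mathrm I(x_t;Z\mid h_t).$$
By the chain rule,
$$\sum_{t>a}\big(\mathrm I(x_t;Z\mid h_t)+\mathrm I(y_t;Z\mid h_t,x_t)\big)\le\mathrm H(Z)\le\log n .$$
This splitting is the one behind Massey's conservation law for directed information. It gives $\mathrm{KL}(J\|P)\le1+\frac12\log n$. The cop always wins under $J$, so Jensen's inequality gives
$$P(y_T=x_T)\ge e^{-\mathrm{KL}(J\|P)}\ge p.\qquad∎$$

By the minimax theorem, there is one randomised cop strategy that wins with probability at least $p$ against every committed strategy. By conditioning on the history (Kuhn's theorem), we may assume that it makes a fresh random choice at each move.

For a skeleton $S$ and a full history $h$, let $q_S(h)$ be the largest probability that this cop loses, over all robber continuations that realise $S$. Put $q_S(h)=0$ if $S$ can no longer be realised. Then:

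* initially $q_S\le1-p$;
* a robber move cannot increase $q_S$;
* the cop's random move preserves $q_S$ in expectation.

Now let $k=\lceil p^{-1}(m+1)\log n\rceil+1$ cops play against an unrestricted robber. Let $h^i$ be the history of the robber and cop $i$. Consider the potential, in the style of Erdős and Selfridge,
$$\sum_S\ \prod_{i=1}^kq_S(h^i).$$
Initially it is at most $n^{m+1}(1-p)^k<1$. Robber moves do not increase it. Independent random moves of the cops preserve its expectation, so the cops always have a joint move that does not increase it.

If no cop were on the robber at time $T$, his actual skeleton would contribute $1$ to the potential. This is impossible, so $c(H)\le k=O(\sqrt n\log^2n)$. ∎

## References

[AF] M. Aigner, M. Fromme, A game of cops and robbers, *Discrete Appl. Math.* 8 (1984), 1–12.

[AP] B. Awerbuch, D. Peleg, Sparse partitions, *Proc. FOCS* 1990.

[B+] P. Bose, L. Esperet, J. Hodor, G. Joret, P. Micek, C. Rambaud, Cops and robber in graphs with bounded vertex cover number, arXiv:2602.07435.

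[BELP] N. Bowler, J. Erde, F. Lehner, M. Pitz, Bounding the cop number of a graph by its genus, arXiv:1911.01758.

[E] J. Erde, A proof of the weak Meyniel Conjecture, arXiv:2611.36721.

[EL] J. Erde, F. Lehner, Improved bounds on the cop number of a graph drawn on a surface, *Extended Abstracts EuroComb 2021*, Springer.

[IMW] V. Iršič, B. Mohar, A. Wesolek, Cops and Robber on hyperbolic manifolds, arXiv:2402.05753.

[M] B. Mohar, The game of Cops and Robber on geodesic spaces, *Canad. J. Math.* (2024), arXiv:2205.11633.

[MT] B. Mohar, C. Thomassen, *Graphs on Surfaces*, Johns Hopkins University Press, 2001, Section 4.4.

[S] B. S. W. Schröder, The copnumber of a graph is bounded by $\lfloor\frac32\,\mathrm{genus}(G)\rfloor+3$, in *Categorical Perspectives*, Birkhäuser, 2001.
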